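\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\PP{\mathcal{P}}
\def\sa{\mathbf{a}}

\begin{document}

\title[A finiteness principle for traces]{A finiteness principle for traces of Sobolev, Besov and Triebel--Lizorkin functions on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Trace theorem, finiteness principle, Sobolev space, Besov space, Triebel--Lizorkin space, Ahlfors regular set, local polynomial approximation}
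\subjclass[2020]{46E35}

\begin{abstract}
We characterize the traces of Sobolev, Besov and Triebel--Lizorkin spaces of any order of smoothness on arbitrary subsets of $\R^n$, and in particular on Ahlfors $d$-regular sets for all $0<d\le n$. A function is a trace if and only if its restrictions to sets of boundedly many points have extensions whose local polynomial approximations admit a common majorant. This condition is equivalent to an explicit multi-point inequality. For Besov and Triebel--Lizorkin spaces the result persists under pointwise convex constraints.
\end{abstract}

\maketitle

\section{Introduction}

The trace problem asks which functions on a set $S\subset\R^n$ are restrictions of functions from a given smoothness class. It goes back to H. Whitney \cite{Wh}. For Sobolev, Besov and Triebel--Lizorkin spaces most known answers depend on the geometry of $S$, see the monographs \cite{JW,Tr}. In this paper we give an answer which holds for every set $S$ and every order of smoothness.

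On Ahlfors $d$-regular sets, A. Jonsson and H. Wallin \cite{JW} described the traces of jets, that is, of a function together with its derivatives. They could dispense with the derivatives when $S$ preserves Markov's inequality. Descriptions by local polynomial approximation are due to P. Shvartsman \cite{Sh06} for $d=n$, and to L. Ihnatsyeva and A. V. V\"ah\"akangas \cite{IV} for $n-1<d<n$. They use the fact that a polynomial is controlled by its values on $S$ at every location and scale. For $d\le n-1$, a range which includes Lipschitz boundaries, this control may be lost. The description itself may then fail, see Remark \ref{example}.

For less regular sets the results fall mainly into two groups. In the first, the smoothness is at most one. Here we mention the theorems on $d$-thick sets by A. Tyulenev and S. Vodop'yanov \cite{TV} and A. Chikalov \cite{Ch}, and the almost sharp description of $W^{1,p}$-traces on compact sets in \cite{Ty}. In the second group the functions are continuous. It contains the results for $W^{1,p}$, $p>n$, and for second order spaces in the plane \cite{Sh09,Sh14,Pl}, and the theorem of C. Fefferman, A. Israel and G. Luli \cite{FIL} for $W^{m,p}$, $p>n$. For $p=\infty$ there is the finiteness principle: a function extends if all its restrictions to sets of at most $N$ points extend with uniformly bounded norms. It was conjectured by Yu. Brudnyi and P. Shvartsman, proved by them for the Zygmund class and $C^{1,\omega}$ \cite{Sh87,BS}, and proved by C. Fefferman for $C^{m,\omega}$ \cite{F1,F2}. There is also a description of traces on closed sets by the existence of atomic expansions \cite{Jo}.

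We show that the finiteness principle holds for finite $p$ as well, once the uniform bound is replaced by a common majorant. For Sobolev spaces, $1<p<\infty$, the statement is as follows. \emph{A function $f$ on $S$ is the trace of a function in $W^{m,p}(\R^n)$ if and only if there is $h\in L^p(\R^n)$ such that, outside a set of capacity zero, any $N$ values of $f$ can be interpolated by a function whose derivatives up to order $m$ are bounded pointwise by $h$.} Here $N$ depends only on $m$ and $n$. We allow $mp\le n$, although single points then have capacity zero.

The precise statements are in Section \ref{trace_sec}. Theorem \ref{main} treats Besov and Triebel--Lizorkin spaces, including exponents below one, and Theorem \ref{sob} treats Sobolev spaces. Both also give an intrinsic form of the condition, an explicit inequality for $N$ values of $f$. It is a higher order relative of the inequalities of P. Haj\l asz \cite{Ha} and of \cite{KYZ}; see \cite{Ku} for multi-point inequalities on the whole space. For $p>n$, the idea of letting one $L^p$ function govern a Whitney-type condition appears in \cite{Sh13}. Theorem \ref{select} allows convex constraints, such as nonnegativity. It extends to these scales the selection principle known for $C^{m-1,1}$ \cite{FIL2}.

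Section \ref{restr_sec} contains the restriction part of the proofs. The main step is Theorem \ref{tree} in Section \ref{tree_sec}. It splits a measure on the leaves of a tree of cubes into pieces with boundedly many atoms, while controlling the moments on all cubes at once. Duality and clustering were applied to finiteness principles in \cite{BM}, and trees in \cite{FSh}. Our lexicographic rank plays the role of the ordered labels in \cite{F1}. In Section \ref{ext_sec} we pass from trees to $\R^n$ by the subdivision rule for B-splines, an averaging in the spirit of \cite{GJ}. Section \ref{dset_sec} returns to Ahlfors regular sets.

We do not construct linear extension operators, we do not cover $W^{m,1}$ or $W^{m,\infty}$, and our value of $N$ is very large.

\section{Preliminaries}

\subsection{Notation}
We write $|x|$ for the maximum norm of a vector, and $Q(x,r)=\{y:|y-x|\le r\}$. Cubes have sides parallel to the axes. The side length of $Q$ is $\ell(Q)$, and $tQ$ is the closed concentric cube of side $t\ell(Q)$. For $j\ge0$, let $\D_j$ be the family of half-open dyadic cubes of side $2^{-j}$, and let $Q_j(x)\in\D_j$ contain $x$. We put $\D=\bigcup_{j\ge0}\D_j$ and $\D_{-1}=\emptyset$. The uncentered maximal operator over cubes is $\M$. The letter $C$ denotes constants which depend only on the numerical parameters. Before Section \ref{dset_sec} they never depend on $S$.

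Let $\PP_k$ be the space of polynomials of degree at most $k$. Given $k\ge1$, $U\in L^1_{\rm loc}(\R^n)$ and $Q\in\D_j$, put
\[
\omega_Q(U)=\inf_{P\in\PP_{k-1}}\fint_{3Q}|U-P|\quad(j\ge1),\qquad \omega_Q(U)=\fint_{3Q}|U|\quad(j=0).
\]
We write $\bar U(x)=t$ if $\fint_{Q(x,r)}|U-t|\to0$ as $r\to0$.

A \emph{sequence} is a family $g=(g_Q)_{Q\in\D}$ of nonnegative numbers, and $g_j(x):=g_{Q_j(x)}$. An integer $N\ge1$ will be fixed in each statement. We put $\Lambda=8N$ and
\[
g^*_Q=\sum\{g_R: R\in\D_j\cup\D_{j-1},\ R\cap\Lambda Q\ne\emptyset\},\qquad Q\in\D_j.
\]

\subsection{Function spaces in $\R^n$}
The letter $A$ stands for $B^\alpha_{pq}(\R^n)$ or $F^\alpha_{pq}(\R^n)$, where $0<p,q\le\infty$. In the first case let $r_0=\min\{1,p\}$. In the second let $p<\infty$ and $r_0=\min\{1,p,q\}$. We always assume that
\begin{equation}\label{range}
\alpha>n(1/r_0-1).
\end{equation}
For $p,q\ge1$ this means $\alpha>0$. Recall that $W^{m,p}=F^m_{p2}$ for $1<p<\infty$. The sequence space $\sa$ corresponding to $A$ is given by
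\[
\|g\|_{\mathbf b^\alpha_{pq}}=\big\|(2^{j\alpha}g_j)_j\big\|_{\ell^q(L^p)},\qquad
\|g\|_{\mathbf f^\alpha_{pq}}=\big\|(2^{j\alpha}g_j)_j\big\|_{L^p(\ell^q)}.
\]

We use the atomic decomposition theorem, see \cite{FJ} and \cite[Theorem 13.8]{Tr}. Let $k>\alpha$ be an integer. Then $U\in A$ if and only if $U=\sum_{Q\in\D}a_Q$, where $a_Q\in C^k(\R^n)$,
\begin{equation}\label{atoms}
\operatorname{supp}a_Q\subset3Q,\qquad|\partial^\gamma a_Q|\le\lambda_Q\ell(Q)^{-|\gamma|}\quad(|\gamma|\le k),
\end{equation}
and $\lambda\in\sa$. Moreover, $\|U\|_A\approx\inf\|\lambda\|_\sa$. No moment conditions are needed, thanks to \eqref{range}.

For $Q\in\D_j$ define
\[
(Tg)_Q=\sum_{i\ge0}\min\{2^{-k(j-i)},2^{-n(i-j)}\}\sum_{R\in\D_i,\ \Lambda R\cap\Lambda Q\ne\emptyset}g_R .
\]

\begin{lem}\label{Tlem}
If $k>\alpha$, then $\|g^*\|_\sa+\|Tg\|_\sa\le C\|g\|_\sa$.
\end{lem}

\begin{proof}
Choose $0<r<r_0$ with $\alpha>n(1/r-1)$, and let $x\in Q$. Since $\sum g_R\le(\sum g_R^r)^{1/r}$, the inner sum above is at most $C2^{(i-j)_+n/r}(\M g_i^r(x))^{1/r}$. Hence, for some $\delta>0$,
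\[
2^{j\alpha}(Tg)_j\le C\sum_i2^{-\delta|i-j|}\big(\M(2^{i\alpha}g_i)^r\big)^{1/r}.
\]
Apply the Hardy--Littlewood or the Fefferman--Stein maximal inequality, and note that $g^*\le2^kTg$.
\end{proof}

\subsection{Traces}
A set $Z$ is \emph{polar} for $A$ if $\sum_jg_j=\infty$ on $Z$ for some $g\in\sa$. A property holds \emph{quasi-everywhere} (q.e.) if it holds outside a polar set. Finite unions of polar sets are polar. If $\alpha>n/p$, only the empty set is polar. For $W^{m,p}$ the polar sets are the sets of Bessel capacity zero, cf.\ \cite[Chapter 4]{AH}; we shall not need this fact.

\begin{lem}\label{leb}
Let $k>\alpha$ and $U=\sum a_Q$, where \eqref{atoms} holds with $\lambda\in\sa$. Then $\omega_Q(U)\le C(T\lambda)_Q$ for all $Q\in\D$, and $\bar U(x)=\sum a_Q(x)$ q.e.
\end{lem}

\begin{proof}
Let $U_j$ be the sum of the $a_R$ with $\ell(R)\ge2^{-j}$. For $Q\in\D_j$,
\[
\fint_{3Q}|U-U_j|\le(T\lambda)_Q,\qquad\sup_{3Q}|\nabla^kU_j|\le C2^{jk}(T\lambda)_Q.
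\]
Taylor's formula gives the first claim for $j\ge1$, and for $j=0$ it is immediate. By Lemma \ref{Tlem}, $\sum_j(T\lambda)_j(x)<\infty$ q.e. At such a point $\sum a_Q(x)$ converges absolutely. The oscillation of $U_j$ on $3Q_j(x)$ is at most $C\sum_{i\le j}2^{i-j}(T\lambda)_i(x)$, which tends to zero. Thus $\fint_{3Q_j(x)}|U-U_j(x)|\to0$.
\end{proof}

For any $S\subset\R^n$, the \emph{trace space} $A|_S$ consists of the functions $f:S\to\R$ such that $\bar U=f$ q.e.\ on $S$ for some $U\in A$. We let $\|f\|_{A|_S}$ be the infimum of $\|U\|_A$ over these $U$.

\section{Trace spaces on arbitrary sets}\label{trace_sec}

Let $E\subset\R^n$ be finite and $j\ge0$. Join two points of $E$ if their distance is at most $2^{-j}$. The connected components of this graph are the \emph{$j$-clusters} of $E$, and $E_j(x)$ is the one containing $x$. For coefficients $c=(c_y)_{y\in E}$, put
\[
\mu_j(c,x)=\max_{|\gamma|<k}\Big|\sum_{y\in E_j(x)}2^{j|\gamma|}(y-x)^\gamma c_y\Big|.
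\]
This measures how far $c$ is from annihilating $\PP_{k-1}$ on the cluster.

\begin{dfn}\label{grad}
Let $f:S\to\R$. A sequence $g$ is a \emph{$(k,N)$-majorant} of $f$ on $S$ if, for every $E\subset S$ with $\#E\le N$, there is $U_E\in L^1_{\rm loc}(\R^n)$ such that $\bar U_E=f$ on $E$ and $\omega_Q(U_E)\le g_Q$ whenever $Q\in\D$ meets $E$. It is a \emph{$(k,N)$-gradient} of $f$ on $S$ if
\begin{equation}\label{ineq}
\sum_{x\in E}c_xf(x)\le\sum_{j\ge0}\sum_{x\in E}g_j(x)\mu_j(c,x)
\end{equation}
for every $E\subset S$ with $\#E\le N$ and every $c\in\R^E$.
\end{dfn}

For example, if $k=1$, $E=\{x,y\}$ and $c=\pm(1,-1)$, then \eqref{ineq} reads
\[
|f(x)-f(y)|\le\sum_{2^{-j}<|x-y|}\big(g_j(x)+g_j(y)\big).
\]

\begin{thm}\label{main}
Let $k>\alpha$ be an integer. There is $N_0=N_0(n,k)$ such that, for $N\ge N_0$, every $S\subset\R^n$ and every $f:S\to\R$, the following are equivalent.
\begin{itemize}
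\item[(a)] $f\in A|_S$.
\item[(b)] $f$ has a $(k,N)$-majorant $g\in\sa$ on $S\setminus Z$, for some polar set $Z$.
\item[(c)] $f$ has a $(k,N)$-gradient $g\in\sa$ on $S\setminus Z$, for some polar set $Z$.
\end{itemize}
In both {\rm(b)} and {\rm(c)}, $\inf\|g\|_\sa\approx\|f\|_{A|_S}$, with constants independent of $S$ and $f$.
\end{thm}

For $p=q=\infty$ it suffices to consider $g_Q=t\ell(Q)^\alpha$, $t\ge0$. We then recover Fefferman's finiteness principle for H\"older spaces of noninteger order.

\begin{thm}\label{sob}
Let $m\ge1$ and $1<p<\infty$. There is $N_1=N_1(n,m)$ such that, for $N\ge N_1$, every $S\subset\R^n$ and every $f:S\to\R$, the following are equivalent.
\begin{itemize}
\item[(a)] $f\in W^{m,p}|_S$.
\item[(b)] There are $h\in L^p(\R^n)$ and a polar set $Z$ with this property: for every $E\subset S\setminus Z$ with $\#E\le N$, there is $U_E\in W^{m,p}(\R^n)$ such that $\bar U_E=f$ on $E$ and $|\partial^\gamma U_E|\le h$ a.e.\ for $|\gamma|\le m$.
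\item[(c)] $f$ has an $(m,N)$-gradient $g\in\mathbf f^m_{p\infty}$ on $S\setminus Z$, for some polar set $Z$.
\end{itemize}
Moreover, $\|f\|_{W^{m,p}|_S}\approx\inf\|h\|_p\approx\inf\|g\|_{\mathbf f^m_{p\infty}}$, with constants independent of $S$ and $f$.
\end{thm}

Theorem \ref{main} is a special case of a selection theorem. Let $\Gamma(x)\subset\R^M$, $x\in S$, be nonempty closed convex sets. We define majorants and gradients of $\Gamma$ as in Definition \ref{grad}, with $U_E$ and $c_x$ taking values in $\R^M$. The condition $\bar U_E(x)=f(x)$ becomes $\bar U_E(x)\in\Gamma(x)$, and the left side of \eqref{ineq} becomes
\[
\Phi(c)=\sum_{x\in E}\,\inf_{y\in\Gamma(x)}\langle c_x,y\rangle\in[-\infty,\infty).
\]

\begin{thm}\label{select}
Theorem \ref{main} holds for $\Gamma$ in place of $f$, with $N_0=N_0(n,k,M)$. Condition {\rm(a)} now says that some $U\in A^M$ satisfies $\bar U(x)\in\Gamma(x)$ q.e.\ on $S$, and the trace norm is replaced by the infimum of $\|U\|_{A^M}$ over such $U$.
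\end{thm}

Taking $\Gamma(x)=\{f(x)\}$ on a given set and $\Gamma(x)=[0,\infty)$ elsewhere, we obtain a description of the traces of nonnegative functions. The following consequence does not mention majorants.

\begin{cor}
Let $S$ be a finite union of sets $S_i$, and write $S_I=\bigcup_{i\in I}S_i$. If $f\in A|_{S_I}$ whenever $\#I\le N_0$, then $f\in A|_S$. For Sobolev spaces,
\[
\|f\|^p_{W^{m,p}|_S}\le C\sum_{\#I\le N_1}\|f\|^p_{W^{m,p}|_{S_I}},
\]
with $C$ depending only on $n,m,p$.
\end{cor}

\begin{proof}
Every set of at most $N$ points lies in some $S_I$ with $\#I\le N$. Take the maximum of the majorants $g$, or of the functions $h$, which belong to the sets $S_I$.
\end{proof}

The three theorems are proved in Section \ref{ext_sec}.

\section{Restriction theorem}\label{restr_sec}

\begin{thm}\label{restr}
Let $k,N\ge1$. If $g$ is a $(k,N)$-majorant of $\Gamma$ on $S$, then $Cg^*$ is a $(k,N)$-gradient of $\Gamma$ on $S$.
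\end{thm}

\begin{proof}
Fix $E$ and $U=U_E$. For $x\in E$ and $j\ge1$, let $P_{j,x}$ be a polynomial attaining $\omega_{Q_j(x)}(U)$, and let $P_{0,x}=0$. Since $\bar U(x)$ exists, $\fint_{3Q_j(x)}|P_{j,x}-\bar U(x)|\to0$. Thus $P_{j,x}(x)\to\bar U(x)$.

If $x,y\in E$ and $|x-y|\le2^{-j}$, then $Q_j(y)\subset3Q_j(x)$. All norms on $\PP_{k-1}$ are equivalent, so on $Q(x,4N2^{-j})$ we have
\begin{align*}
|P_{j,x}-P_{j,y}|&\le C(g_j(x)+g_j(y)),\\
|P_{j,x}-P_{j-1,x}|&\le C(g_j(x)+g_{j-1}(x))\qquad(j\ge1).
\end{align*}
In each $j$-cluster $G$ choose a point $x_G$, and put $P_G=P_{j,x_G}$. For $j\ge1$, let $G'$ be the $(j-1)$-cluster containing $G$. Chaining the two estimates inside $G'$ gives $|P_G-P_{G'}|\le Cg_j^*(x_G)$ on $Q(x_G,2^{-j})$. Expand $P_G-P_{G'}$ in powers of $2^j(\cdot-x_G)$ to get
\[
\sum_{x\in G}\langle c_x,(P_G-P_{G'})(x)\rangle\le Cg_j^*(x_G)\mu_j(c,x_G).
\]
Sum over $G$ and $j\ge1$. For large $j$ the clusters are single points, so the left sides telescope to $\sum_x\langle c_x,\bar U(x)\rangle\ge\Phi(c)$.
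\end{proof}

\section{A decomposition on trees}\label{tree_sec}

Let $\mathcal T$ be a finite rooted tree with set of leaves $X$. We write $u\le v$, and say that $u$ is \emph{below} $v$, if $u=v$ or $u$ is a descendant of $v$. Each vertex $v$ carries a closed cube $K_v$ of side $\ell_v$, and $K_u\subset K_v$ for $u\le v$. Each leaf $a$ carries a point $x_a\in K_a$ and a vector $e_a\in\R^M$.

An \emph{index} is a pair $\beta=(\gamma,\nu)$ with $|\gamma|<k$ and $1\le\nu\le M$. Its degree is $|\beta|=|\gamma|$, and $D$ is the number of indices. For $\xi\in\R^X$ and $z\in K_v$ define the \emph{moments}
\[
m_\beta(\xi;v,z)=\ell_v^{-|\beta|}\sum_{a\in X,\ a\le v}\xi(a)\,e_{a,\nu}\,(x_a-z)^\gamma
\]
and the seminorms
\[
|\xi|_{v,z}=\max_\beta|m_\beta(\xi;v,z)|,\qquad|\xi|_v=\max_{z\in K_v}|\xi|_{v,z}.
\]
By the binomial formula, $|\xi|_v\le\kappa|\xi|_{v,z}$ for all $z\in K_v$, where $\kappa=2^k$.

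\begin{thm}\label{tree}
Let $N_0=(D+1)^{(k+1)^{2D}}$. Every $\xi\in[0,\infty)^X$ is a finite sum of vectors $\xi^i\in[0,\infty)^X$, each supported on at most $N_0$ leaves, such that
\[
\sum_i|\xi^i|_v\le C|\xi|_v\qquad\text{for every }v\in\mathcal T.
\]
The constant $C$ depends only on $n$, $k$ and $M$.
\end{thm}

We build the pieces from the leaves upwards. Pieces are merged only if their moments nearly cancel. Each merger is followed by a step of Gaussian elimination, which uses earlier pieces. This step raises a rank that is bounded in advance.

\subsection{Pivots and blocks}
Fix $z$. An index $\beta$ is \emph{leading} for $\xi$ at $v$ if $|m_\beta(\xi;v,z)|=|\xi|_{v,z}>0$. It is a \emph{pivot} if $|m_\beta(\xi;v,z)|\ge\frac12|\xi|_{v,z}>0$.

\begin{lem}\label{pivot}
Let $\xi$ be supported below $b$, let $z\in K_b$ and $b\le u\le v$, and put $t=\ell_v/\ell_u$.
\begin{itemize}
\item[(i)] If $\beta$ is leading at $v$, then $|\xi|_{u,z}\ge t^{|\beta|}|\xi|_{v,z}$.
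\item[(ii)] If $\beta$ is a pivot at $b$, then $|\xi|_{u,z}\le2t^{|\beta|}|\xi|_{v,z}$.
\item[(iii)] If $\beta$ is a pivot at $b$, and some leading index at $v$ has degree at least $|\beta|$, then $\beta$ is a pivot at $v$.
\end{itemize}
\end{lem}

\begin{proof}
We have $m_\beta(\xi;u,z)=t^{|\beta|}m_\beta(\xi;v,z)$, which gives (i). It also shows that, for $|\beta'|\ge|\beta|$, the inequality $|m_{\beta'}|\le2|m_\beta|$ passes from $b$ to all ancestors of $b$. This gives (iii). It gives (ii) as well, since the moments of degree at most $|\beta|$ at $u$ are bounded by $t^{|\beta|}|\xi|_{v,z}$.
\end{proof}

In particular, the signs of the moments of such a $\xi$ are the same at all $v\ge b$.

\begin{dfn}
Blocks are defined by recursion on the rank. A \emph{block} consists of a \emph{base} $b\in\mathcal T$, a point $z\in K_b$, a vector $\xi\in[0,\infty)^X$, a \emph{price} $\pi:\mathcal T\to[0,\infty)$, and a list $(H_1,\beta_1),\dots,(H_r,\beta_r)$ with $0\le r\le2D$. The $\beta_i$ are indices, and the \emph{rank} of the block is
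\[
\rho=\sum_{i=1}^r(k-|\beta_i|)(k+1)^{2D-i}<(k+1)^{2D}.
\]
The $H_i$ are blocks of smaller rank, with the same point $z$ and with bases below $b$. Denote their vectors and prices by $\eta_i$ and $\pi_i$, and put $\eta_{r+1}=\xi$. We require the following.
\begin{itemize}
\item[(B1)] $\xi$ is supported on at most $(D+1)^\rho$ leaves, all below $b$.
\item[(B2)] $|\xi|_u\le\kappa3^\rho\pi(u)$ for all $u$. Also $\pi(u)=|\xi|_{u,z}$ for $u\ge b$, and $\pi(u)=0$ if $u$ is not comparable with $b$.
\item[(B3)] For $i\le r$, $\beta_i$ is a pivot of $\eta_i$ at $b$. If $i$ is even, then $\beta_i=\beta_{i-1}$ and the $\beta_i$-moments of $\eta_{i+1},\dots,\eta_{r+1}$ at $b$ vanish. If $i$ is odd, then $\beta_i$ is also a pivot of $\eta_{i+1}$ at $b$, and the $\beta_i$-moments of $\eta_i$ and $\eta_{i+1}$ have opposite signs. The last sentence is waived if $i=r$ and $|\xi|_b=0$.
\item[(B4)] For $i\le r$, we have $|\xi|_{b,z}\,\eta_i\le|\eta_i|_{b,z}\,\xi$ on $X$, and $|\xi|_{b,z}\,\pi_i(u)\le|\eta_i|_{b,z}\,\pi(u)$ for $u<b$.
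\end{itemize}
\end{dfn}

Thus the entries of the list come in pairs of opposite signs, possibly followed by one unpaired entry. By (B3), different pairs have different indices. Hence $r<2D$ if $|\xi|_b>0$. Multiplying $\xi$ and $\pi$ by a positive number gives a block again.

\subsection{Merging blocks}
Put $L=4\cdot3^D$ and $\varepsilon=1/(4L\kappa)$.

\begin{lem}\label{merge}
Consider at most $D+1$ blocks with bases below $v$, vectors $\xi^1,\xi^2,\dots$ and prices $\pi^1,\pi^2,\dots$. Assume that the first has the largest rank, and that $\sigma=\sum_l\xi^l$ satisfies $|\sigma|_v<\varepsilon|\xi^1|_v$. Then $\sigma$ is the sum of the vectors of finitely many blocks with bases below $v$, whose prices add up to at most $\sum_l\pi^l(u)$ at each $u<v$, and to at most $2L|\sigma|_v$ at $v$.
\end{lem}

\begin{proof}
Let $H$ be the first block, and let $b,z,\rho$ and $(H_i,\beta_i)_{i\le r}$ be its data. All moments are taken at $z$, and we abbreviate $\|\cdot\|_u=|\cdot|_{u,z}$. Then $\|\xi^1\|_v>0$ and
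\begin{equation}\label{small}
L\|\sigma\|_v\le\tfrac14\|\xi^1\|_v .
\end{equation}

\emph{The new list.} Let $\beta^*$ be leading for $\xi^1$ at $v$. Call $i\le r$ \emph{stable} if $|\beta_i|\le|\beta^*|$ and $\beta_i$ is a pivot of $\eta_i$ at $v$.

Suppose that all $i$ are stable. If $r$ is even, append $(H,\beta^*)$ to the list. If $r$ is odd, append $(H,\beta_r)$; by Lemma \ref{pivot}(iii), $\beta_r$ is a pivot of $\xi^1$ at $v$.

Otherwise, let $i$ be the first unstable number, and let $i_0$ be the odd one of $i-1$ and $i$. Keep the entries before $i_0$, discard the others, and append one entry. If $|\beta^*|<|\beta_i|$, append $(H,\beta^*)$. If not, append $(H_i,\beta')$, where $\beta'$ is leading for $\eta_i$ at $v$; by Lemma \ref{pivot}(iii), $|\beta'|<|\beta_i|$. In both cases the degree in position $i_0$ drops, because $\beta_{i_0}=\beta_i$.

The new list has length $r'\le2D$. It defines a rank $\rho'>\rho$, as one sees by reading the rank in base $k+1$. Its entries satisfy (B3) at $v$, apart from the conditions on the main vector, which is still to be defined. If $r'$ is odd, the last index is leading for the last entry.

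Let $\eta$ and $\pi_\eta$ be the vector and the price of an entry of the new list. We claim that
\begin{equation}\label{cheap}
\|\xi^1\|_v\,\eta\le2\|\eta\|_v\,\xi^1,\qquad\|\xi^1\|_v\,\pi_\eta(u)\le2\|\eta\|_v\,\pi^1(u)\quad(u<v).
\end{equation}
This is trivial for the entry $H$. Any other entry is an $H_i$ with $|\beta_i|\le|\beta^*|$. Then parts (i) and (ii) of Lemma \ref{pivot} give
\[
\frac{\|\eta\|_u}{\|\eta\|_v}\le2\,\frac{\|\xi^1\|_u}{\|\xi^1\|_v},\qquad b\le u\le v.
\]
By (B2), this is the second inequality in \eqref{cheap} for $b\le u<v$. Taking $u=b$ and using (B4), we get the first inequality, and the second one for $u<b$. For the remaining $u$ we have $\pi_\eta(u)=0$.

\emph{Elimination.} From now on $\eta_i$ and $\beta_i$ refer to the new list. Start from $\sigma$ and go through the complete pairs in order. At each pair, subtract a nonnegative multiple of the member of suitable sign, so that the moment belonging to this pair becomes zero. Earlier zeros are preserved. The seminorm $\|\cdot\|_v$ of the subtracted vector is at most twice that of the current one. Hence the result has seminorm at most $3^D\|\sigma\|_v$, and so does the sum of the seminorms of the subtracted vectors.

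If $r'$ is odd, subtract in addition the nonnegative multiple of $\eta_{r'}$ of seminorm $3^{D+1}\|\sigma\|_v$. Afterwards the $\beta_{r'}$-moment has modulus at least $2\cdot3^D\|\sigma\|_v$, while the seminorm is at most $4\cdot3^D\|\sigma\|_v$. Unless $\|\sigma\|_v=0$, the index $\beta_{r'}$ is therefore a pivot, and the sign of this moment is opposite to that for $\eta_{r'}$.

We have obtained
\[
\sigma=\xi'+\sum_i\theta_i\eta_i,\qquad\theta_i\ge0,\qquad\|\xi'\|_v\le L\|\sigma\|_v,\qquad\sum_i\theta_i\|\eta_i\|_v\le L\|\sigma\|_v,
\]
and (B3) holds at $v$ for $\xi'$ and the new list. By \eqref{small} and \eqref{cheap},
\begin{equation}\label{half}
\sum_i\theta_i\eta_i\le\tfrac12\xi^1,\qquad\sum_i\theta_i\pi_{\eta_i}(u)\le\tfrac12\pi^1(u)\quad(u<v).
\end{equation}

\emph{The new block.} Give $\xi'$ the base $v$, the point $z$ and the new list. Put $\pi'(u)=\frac12\sum_l\pi^l(u)$ for $u<v$, and define $\pi'$ elsewhere by (B2). By \eqref{half}, $\frac12\sigma\le\xi'\le\sigma$, which gives (B1). For $u<v$,
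\[
|\xi'|_u\le\sum_l|\xi^l|_u+\sum_i\theta_i|\eta_i|_u\le\kappa3^\rho\cdot\tfrac32\sum_l\pi^l(u)=\kappa3^{\rho+1}\pi'(u),
\]
which gives (B2). Finally, (B4) follows from \eqref{cheap}, because $\|\xi'\|_v\le\frac14\|\xi^1\|_v$, $\xi^1\le2\xi'$, and $\pi^1(u)\le2\pi'(u)$ for $u<v$.

The required blocks are this one and the multiples, by the positive $\theta_i$, of the entries of its list. Their total price is bounded by \eqref{half} at $u<v$, and it is at most $2L\|\sigma\|_v$ at $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Put $C_0=(D+1)\varepsilon^{-1}(1+\varepsilon^{-1})^{D+1}$. We prove the following by induction from the leaves. For each $v$, the restriction of $\xi$ to the leaves below $v$ is a sum of vectors of blocks with bases below $v$, whose prices add up to at most $C_0|\xi|_u$ at every $u\le v$. At the root, this and (B1), (B2) give the theorem.

At a leaf $a$, take one block with base $a$, point $x_a$ and empty list. At any other vertex $v$, collect the blocks of its children, with vectors $\xi^1,\dots,\xi^I$. They satisfy the price bound at all $u<v$, since a price vanishes on the other branches. It remains to arrange the bound at $v$.

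Consider the polytope of all $\lambda\in[0,\infty)^I$ such that $\sum_i\lambda_i=I$ and $\sum_i\lambda_i\xi^i$ has the same moments at $v$ as $\xi$. It is defined by $D+1$ linear equations, so its extreme points have at most $D+1$ nonzero coordinates. Write $(1,\dots,1)$ as a convex combination $\sum_lt_l\lambda^l$ of extreme points. This splits the blocks into groups, the $l$th group consisting of the nonzero multiples $t_l\lambda_i^l$ of the given blocks. Total vectors and total prices are unchanged. The $l$th group has at most $D+1$ members, and its sum $\sigma$ satisfies $|\sigma|_v=t_l|\xi|_v$.

In each group choose a member of largest rank. If Lemma \ref{merge} applies, replace the group by the blocks it provides, and stop. Otherwise this member has seminorm $|\cdot|_v$ at most $\varepsilon^{-1}|\sigma|_v$. Set it aside and repeat with the rest of the group. In doing so, $|\sigma|_v$ grows by a factor of at most $1+\varepsilon^{-1}$. There are at most $D+1$ steps, and $2L\le\varepsilon^{-1}$. Hence the blocks obtained from the $l$th group have total price at most $C_0t_l|\xi|_v$ at $v$. The total prices at $u<v$ have not increased. Summing over $l$ completes the induction.
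\end{proof}

\section{Extension theorems}\label{ext_sec}

\subsection{Constructing the extension}
The next proposition involves no function space.

\begin{prop}\label{ext}
Let $k\ge1$ and $N\ge N_0$, and let $g$ be a $(k,N)$-gradient of $\Gamma$ on $S$. There are $a_Q\in C^{k+1}(\R^n;\R^M)$, $Q\in\D$, supported in $3Q$, such that
\[
|\partial^\gamma a_Q|\le Cg_Q^*\ell(Q)^{-|\gamma|}\quad(|\gamma|\le k+1)
\]
and $\sum_Qa_Q(x)\in\Gamma(x)$ for every $x$ in $S'=\{x\in S:\sum_jg_j^*(x)<\infty\}$.
\end{prop}

Let $B$ be the $(k+3)$-fold convolution of $\chi_{[0,1]}$. It is a nonnegative $C^{k+1}$ function with support $[0,k+3]$. Its integer translates add up to one, and
\[
B(t)=2^{-k-2}\sum_{i=0}^{k+3}\binom{k+3}{i}B(2t-i).
\]
Here the coefficients with even $i$ add up to one, and so do those with odd $i$. For $\nu\in\mathbb Z^n$, the support of $\prod_iB(2^j(k+3)x_i-\nu_i)$ is a cube $K$ of side $2^{-j}$. Denote this function by $\varphi_K$, and the family of these cubes by $\K_j$. Then
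\begin{equation}\label{refine}
\sum_{K\in\K_j}\varphi_K=1,\qquad\varphi_K=\sum_{K'\in\K_{j+1}}\tau(K,K')\varphi_{K'},\qquad\sum_{K\in\K_j}\tau(K,K')=1,
\end{equation}
where $\tau(K,K')\ge0$, and $\tau(K,K')=0$ unless $K'\subset K$. For $K\in\K_j$ put
\[
w_K=\sum\{g_R:R\in\D_j,\ R\cap(2N+1)K\ne\emptyset\}.
\]
If $x\in K$, then $w_K\le g_j^*(x)$. For coefficients $c_x\in\R^M$ indexed by a finite set, put
\[
\|c\|_K=\max_{z\in K}\max_{|\gamma|<k}\Big|\sum_x\varphi_K(x)\,2^{j|\gamma|}(x-z)^\gamma c_x\Big|.
\]
The following lemma removes the bound on the number of points.

\begin{lem}\label{dual}
For every finite $E_0\subset S'$ and all $c=(c_x)_{x\in E_0}$,
\[
\Phi(c)\le C_1\sum_{j\ge0}\sum_{K\in\K_j}w_K\|c\|_K,
\]
where $C_1$ depends only on $n,k,M,N$.
\end{lem}

\begin{proof}
We may assume that $\Phi(c)>-\infty$. Let $J$ be so large that the points of $E_0$ are more than $2^{-J}$ apart.

We form a finite forest. Its vertices of depth $j\le J$ are the chains $v=(K^0,\dots,K^j)$ with $K^i\in\K_i$, $K^{i+1}\subset K^i$ and $K^j\cap E_0\ne\emptyset$. The children of a chain are its continuations by one cube. Put
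\[
K_v=K^j,\qquad w_v=w_{K^j},\qquad\tau_v=\prod_{i<j}\tau(K^i,K^{i+1}).
\]
To a chain $v$ of depth $J$ attach one leaf $a$ for each $x\in E_0\cap K_v$, with
\[
K_a=K_v,\quad x_a=x,\quad e_a=c_x,\quad w_a=\sum_{j>J}g_j(x),\quad\xi(a)=\tau_v\varphi_{K_v}(x).
\]
Let $v$ be any chain. By \eqref{refine}, the numbers $\xi(a)$ with $a\le v$ and $x_a=x$ add up to $\tau_v\varphi_{K_v}(x)$. Thus $|\xi|_v=\tau_v\|c\|_{K_v}$, and the numbers $\xi(a)$ with $x_a=x$ add up to one. Also by \eqref{refine}, the $\tau_v$ of the chains ending at a given cube add up to one. Therefore, summing over all vertices,
\begin{equation}\label{cost}
\sum_vw_v|\xi|_v=\sum_{j\le J}\sum_{K\in\K_j}w_K\|c\|_K+\sum_{x\in E_0}|c_x|\sum_{j>J}g_j(x).
\end{equation}

Now let $\eta\ge0$ be supported on at most $N$ leaves. Put $E=\{x_a:\eta(a)>0\}$ and $c^\eta_x=\sum_{x_a=x}\eta(a)c_x$ for $x\in E$. We claim that
\begin{equation}\label{piece}
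\Phi(c^\eta)\le C\sum_vw_v|\eta|_v.
\end{equation}
Let $j\le J$. If $v$ has depth $j$, the points $x_a$ with $a\le v$ and $\eta(a)>0$ lie in $K_v$, and hence in a single $j$-cluster of $E$. So, for $x\in E$, the sum defining $\mu_j(c^\eta,x)$ splits into contributions of whole vertices $v$ of depth $j$. For each of them $\operatorname{dist}(x,K_v)\le(N-1)2^{-j}$. Consequently $g_j(x)\le w_v$, and the contribution of $v$ is at most $N^k|\eta|_v$. This gives
\[
\sum_{x\in E}g_j(x)\mu_j(c^\eta,x)\le N^{k+1}\sum_{v\text{ of depth }j}w_v|\eta|_v.
\]
For $j>J$ the clusters are points, and $\mu_j(c^\eta,x)=\sum_{x_a=x}|\eta|_a$. Thus \eqref{piece} follows from the definition of a gradient.

Apply Theorem \ref{tree} in each tree of the forest, to get $\xi=\sum_i\xi^i$. Since $\xi^i\ge0$, each $c^{\xi^i}_x$ is a nonnegative multiple of $c_x$, and these multiples add up to $c_x$. Hence
\[
\Phi(c)=\sum_i\Phi(c^{\xi^i})\le C\sum_vw_v\sum_i|\xi^i|_v\le C\sum_vw_v|\xi|_v.
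\]
Insert \eqref{cost} and let $J\to\infty$. The last term of \eqref{cost} tends to zero, because $E_0\subset S'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
For $K\in\K_j$, let $\mathcal B_K$ be the convex hull of the polynomials $\pm2^{j|\gamma|}(\cdot-z)^\gamma e$, where $z\in K$, $|\gamma|<k$ and $e$ is a coordinate vector of $\R^M$. The product $\mathcal Y=\prod_KC_1w_K\mathcal B_K$ is compact and convex. For $x\in S'$ and $P=(P_K)\in\mathcal Y$, put
\[
L_x(P)=\sum_K\varphi_K(x)P_K(x).
\]
The terms of level $j$ contribute at most $C_1g^*_j(x)$. So the series converges uniformly on $\mathcal Y$, and $L_x$ is continuous.

For finite $E_0\subset S'$, the image of $\mathcal Y$ under $(L_x)_{x\in E_0}$ is a compact convex set with support function $C_1\sum_Kw_K\|c\|_K$. By Lemma \ref{dual} it cannot be strictly separated from the closed convex set $\prod_{x\in E_0}\Gamma(x)$. Hence the two sets meet. By compactness there is one $P\in\mathcal Y$ with $L_x(P)\in\Gamma(x)$ for all $x\in S'$.

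For $Q\in\D_j$, let $a_Q$ be the sum of $\varphi_KP_K$ over the cubes $K\in\K_j$ with center in $Q$. There are $(k+3)^n$ such cubes, and they satisfy $K\subset3Q$ and $w_K\le g_Q^*$.
\end{proof}

\subsection{Besov and Triebel--Lizorkin spaces}

\begin{proof}[Proof of Theorems \ref{main} and \ref{select}]
Assume (a), and take an atomic decomposition of $U$ with $\|\lambda\|_\sa\le C\|U\|_{A^M}$. By Lemmas \ref{Tlem} and \ref{leb}, (b) holds with $U_E=U$ and $g=CT\lambda$. Theorem \ref{restr} and Lemma \ref{Tlem} show that (b) implies (c).

Assume (c), and apply Proposition \ref{ext} on $S\setminus Z$. Then $U=\sum a_Q$ satisfies $\|U\|_{A^M}\le C\|g^*\|_\sa\le C\|g\|_\sa$. The set where $\sum_jg_j^*=\infty$ is polar. Hence $\bar U(x)\in\Gamma(x)$ q.e.\ on $S$, by Lemma \ref{leb}.
\end{proof}

\subsection{Sobolev spaces}
In this subsection $k=m$ and $M=1$. A direct use of Proposition \ref{ext} would only give an extension in $F^m_{p\infty}$. We shall first delete unnecessary cubes from the gradient, using the following lemma.

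\begin{lem}\label{tails}
Let $g$ be a $(k,N)$-gradient of $f$ on $S$ with $g^*\le Cg$. Let $g'$ be a sequence such that $\sum_{i\ge j}g_i(x)\le4\sum_{i\ge j}g_i'(x)$ for all $x\in S$ and $j\ge0$. Then $C'g'$ is a $(k,N)$-gradient of $f$ on $S$.
\end{lem}

\begin{proof}
Fix $E$ and $c$, and put $\nu_j(y)=\min_{i\ge j}\mu_i(c,y)$. The minimum exists, since $\mu_i(c,y)=|c_y|$ for large $i$. Fix $j$ and $x\in E$. For each $y\in E_j(x)$ choose $i(y)\ge j$ attaining $\nu_j(y)$. The clusters $E_{i(y)}(y)$ are nested or disjoint, so the maximal ones partition $E_j(x)$. Re-expanding the monomials at the points $y$, we get $\mu_j(c,x)\le C\sum_{y\in E_j(x)}\nu_j(y)$. Also $g_j(x)\le g_j^*(y)\le Cg_j(y)$ for these $y$. Thus the right side of \eqref{ineq} is at most
\[
C\sum_{y\in E}\sum_jg_j(y)\nu_j(y)\le4C\sum_{y\in E}\sum_jg'_j(y)\nu_j(y).
\]
The inequality follows by summation by parts, because $\nu_j(y)$ is nondecreasing in $j$. Finally, $\nu_j(y)\le\mu_j(c,y)$.
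\end{proof}

By Markov's inequality there is an integer $s=s(n,m)\ge1$ with the following property. If $E\subset Q\in\D_j$ meets every cube of $\D_{j+s}$ inside $Q$, then
\begin{equation}\label{net}
\sup_Q|P|\le2\sup_E|P|,\qquad P\in\PP_m.
\end{equation}
We take $N_1=\max\{N_0,2^{sn}\}$.

\begin{proof}[Proof of Theorem \ref{sob}]
If (a) holds, take $U_E=U$ and $h=\max_{|\gamma|\le m}|\partial^\gamma U|$ in (b). If (b) holds, the Poincar\'e inequality shows that $g_Q=C\ell(Q)^m\fint_{3Q}h$ is a majorant. Since $2^{jm}g_j^*\le C\M h$, Theorem \ref{restr} gives (c). It remains to deduce (a) from (c).

\emph{Step 1: regularization.} Put $h=\sup_j2^{jm}g_j$. We may assume that $h\ne0$, since otherwise $f=0$ on $S\setminus Z$. Let $\lambda_Q$ be the least integer power of two which is at least $\fint_Rh$ for every cube $R\supset Q$. Then $\lambda_Q\le2\M h$ on $Q$, and $\lambda$ does not decrease on passing to a subcube. Also
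\begin{equation}\label{doubling}
\lambda_R\le C\lambda_Q\qquad\text{if }\ell(R)\ge\ell(Q)\text{ and }2\Lambda R\cap2\Lambda Q\ne\emptyset.
\end{equation}
Replace $g$ by the larger sequence $g_Q=\ell(Q)^m\lambda_Q$. It is still a gradient, and $g^*\le Cg$.

Call $Q$ \emph{principal} if $Q\in\D_0$, or if $\lambda_Q$ exceeds the value of $\lambda$ at the parent of $Q$. Put $t_j=\sum_{i\ge j}g_i$. Summing geometric series, we find
\begin{equation}\label{principal}
\sum_{Q\text{ principal}}\lambda_Q\chi_Q\le4\M h,\qquad t_j\le2g_j+2\sum_{Q\text{ principal},\ \ell(Q)<2^{-j}}g_Q\chi_Q.
\end{equation}
So the principal part of $g$ lies in $\mathbf f^m_{p1}$, and $\{t_0=\infty\}$ is polar for $W^{m,p}$. This argument applies to any element of $\mathbf f^m_{p\infty}$. Hence $F^m_{p\infty}$ and $W^{m,p}$ have the same polar sets. Let $S'=\{x\in S\setminus Z:t_0(x)<\infty\}$.

\emph{Step 2: deleting cubes.} Call $Q\in\D_j$ \emph{active} if it contains a point $y\in S'$ with $t_j(y)\le4g_Q$. If the parent of $Q$ has the same value of $\lambda$, then $t_{j-1}(y)\le3g_{j-1}(y)$. So the same point $y$ shows that all ancestors of $Q$ with the same value of $\lambda$ are active.

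Let $g'_Q=g_Q$ if $Q$ is active or principal, and $g'_Q=0$ otherwise. Let $y\in S'$. If $Q_j(y)$ is active, then \eqref{principal} gives $t_j(y)\le2\sum_{i\ge j}g'_i(y)$. If not, then $2g_j(y)\le t_j(y)/2$, and \eqref{principal} gives $t_j(y)\le4\sum_{i\ge j}g'_i(y)$. By Lemma \ref{tails}, $Cg'$ is a gradient of $f$ on $S'$.

Proposition \ref{ext} now gives functions $a_Q$ with $\sum a_Q=f$ on $S'$. For $|\gamma|\le m+1$ they satisfy
\begin{equation}\label{level}
\sum_{Q\in\D_i}|\partial^\gamma a_Q|\le C2^{i(|\gamma|-m)}\sum_{R\in\D_i\cup\D_{i-1},\ g'_R\ne0}\lambda_R\chi_{2\Lambda R}.
\end{equation}
By \eqref{doubling}, the last sum at $x$ is at most $C\lambda_{Q_i(x)}\le C\M h(x)$. Let $U_j$ be the sum of the $a_Q$ with $\ell(Q)\ge2^{-j}$. Then $U_j$ converges in $W^{m-1,p}$ to a function $U$ of norm at most $C\|h\|_p$. Lemma \ref{leb}, applied to $F^m_{p\infty}$ with $m+1$ in place of $k$, shows that $\bar U=f$ q.e.\ on $S$. It suffices to prove that $\sup_j\|\nabla^mU_j\|_p\le C\|h\|_p$.

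\emph{Step 3: full cubes.} Call an active cube $Q\in\D_j$ \emph{full} if every $R\in\D_{j+s}$ inside $Q$ is active and has $\lambda_R=\lambda_Q$. We claim that then
\begin{equation}\label{full}
|\nabla^mU_j|\le C\lambda_Q\qquad\text{on }2\Lambda Q.
\end{equation}
Choose in each such $R$ a point which makes it active. These points form a set $E\subset S'\cap Q$ with $\#E\le N$, and $t_j\le4g_Q$ on $E$. The set $E$ is a single $i$-cluster for $i\le j$. So if $c\in\R^E$ annihilates $\PP_{m-1}$, then \eqref{ineq} gives
\[
\Big|\sum_{y\in E}c_yf(y)\Big|\le Cg_Q\sum_{y\in E}|c_y|.
\]
By duality, $|f-P|\le Cg_Q$ on $E$ for some $P\in\PP_{m-1}$.

By \eqref{level}, $|f-U_j|\le Ct_j\le Cg_Q$ on $E$. By \eqref{level} and \eqref{doubling}, $|\nabla^{m+1}U_j|\le C2^j\lambda_Q$ on $2\Lambda Q$. Hence the Taylor polynomial $P'\in\PP_m$ of $U_j$ at the center of $Q$ satisfies $|P'-P|\le Cg_Q$ on $E$. By \eqref{net} the same holds on $Q$. Since $\nabla^mP=0$, we get $|\nabla^mP'|\le C\lambda_Q$, and \eqref{full} follows.

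\emph{Step 4: the other cubes.} Let $\mathcal F$ consist of the principal cubes and of the active cubes which are not full. We show that
\[
G=\sum_{Q\in\mathcal F}\lambda_Q\chi_{2\Lambda Q}
\]
satisfies $\|G\|_p\le C\|h\|_p$. Say that a cube has \emph{type $t$} if it is active and its value of $\lambda$ is $t$. For principal $Q$ put $r(Q)=Q$. Any other $Q\in\mathcal F$ has a descendant $r(Q)$, at most $s$ generations down, which is not of type $\lambda_Q$ although its parent is.

Fix $t$. The cubes which are not of type $t$ but have a parent of type $t$ are pairwise disjoint. Indeed, a dyadic cube lying between two nested cubes of type $t$ has type $t$, by Step 2. Each of these disjoint cubes equals $r(Q)$ for at most $s$ nonprincipal cubes $Q$, and $t\le2\M h$ on it. Summing over the powers of two $t$, and using \eqref{principal}, we get
\[
\sum_{Q\in\mathcal F}\lambda_Q\chi_{r(Q)}\le4(s+1)\M h.
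\]
We conclude by the duality argument used for porous sets in \cite[Section 2.4]{IV}. For $\psi\ge0$ we have $\int_{2\Lambda Q}\psi\le C\int_{r(Q)}\M\psi$. Thus
\[
\int G\psi\le C\int\M h\,\M\psi\le C\|h\|_p\|\psi\|_{p'}.
\]

\emph{Step 5: conclusion.} Fix $x$ and $J$. Let $j\le J$ be the largest level at which $x\in2\Lambda Q$ for some full $Q\in\D_j$. If there is none, put $j=-1$ and $U_{-1}=0$. By \eqref{full} and \eqref{doubling}, $|\nabla^mU_j(x)|\le C\M h(x)$. By \eqref{level}, the level $j+1$ contributes at most $C\M h(x)$ to $\nabla^mU_J(x)$. The levels from $j+2$ to $J$ involve only cubes $R\in\mathcal F$ in \eqref{level}, so together they contribute at most $CG(x)$. Hence $|\nabla^mU_J|\le C(\M h+G)$ for all $J$. Since $p>1$, it follows that $U\in W^{m,p}$ and $\|U\|_{W^{m,p}}\le C\|h\|_p$.
\end{proof}

\section{Remarks on Ahlfors regular sets}\label{dset_sec}

A closed set $S$ is a \emph{$d$-set} if $\mathcal H^d(S\cap Q(x,r))\approx r^d$ for $x\in S$ and $0<r\le1$. Let $\D_j(S)$ be the family of cubes in $\D_j$ which meet $S$, and put
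\[
[g]_{pq}=\Big(\sum_{j\ge0}2^{jq(\alpha-(n-d)/p)}\Big(\sum_{Q\in\D_j(S)}2^{-jd}g_Q^p\Big)^{q/p}\Big)^{1/q},
\]
with the usual modifications for infinite exponents. The next theorem covers all the dimensions excluded in \cite{IV}. Its constants may depend on the regularity constants of $S$.

\begin{thm}\label{dset}
Let $S$ be a $d$-set, $0<d\le n$. Assume \eqref{range}, and let $(n-d)/p<\alpha<k$ and $N\ge N_0$. A function $f:S\to\R$ coincides $\mathcal H^d$-a.e.\ with $\bar U$ for some $U\in B^\alpha_{pq}(\R^n)$ if and only if, outside an $\mathcal H^d$-null set, it has a $(k,N)$-gradient $g$ with $[g]_{pq}<\infty$. Moreover, $\inf\|U\|_{B^\alpha_{pq}}\approx\inf[g]_{pq}$. If $d<n$, the same holds for $F^\alpha_{pq}(\R^n)$, with $[g]_{pp}$ in place of $[g]_{pq}$.
\end{thm}

\begin{proof}
For $g\in\sa$ we have
\[
\|g_j\|_{L^p(S,\mathcal H^d)}\le C2^{-j(\alpha-(n-d)/p)}\|g\|_\sa.
\]
So polar subsets of $S$ are $\mathcal H^d$-null. Theorem \ref{main} holds for arbitrary sets, and we apply it to $S$ with a null set removed. Only cubes meeting $S$ enter \eqref{ineq}, so we may assume that $g$ vanishes on the others. Then $\|g\|_{\mathbf b^\alpha_{pq}}=[g]_{pq}$.

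If $d<n$, then $S$ is porous. Hence the cubes $Q$ meeting $S$ contain subcubes $r(Q)$ of comparable size which have bounded overlap, see \cite[Section 2.4]{IV}. By the Fefferman--Stein inequality, replacing $\chi_Q$ by $\chi_{r(Q)}$ changes $\|g\|_{\mathbf f^\alpha_{pq}}$ by a bounded factor. Bounded overlap then gives $\|g\|_{\mathbf f^\alpha_{pq}}\approx[g]_{pp}$.
\end{proof}

\begin{rmk}\label{example}
For $d\le n-1$ the local polynomial approximations of $f$ on $S$ do not suffice to characterize traces. Let $S\subset\R^2$ be the $1$-set formed by the points $(t,0)$ and $(t,t^2)$, $0\le t\le1$. Fix $1<\delta<3/2$, and put $f(t,0)=0$ and $f(t,t^2)=t^{2\delta-1}$.

Let $x\in S$ have first coordinate $t$, and let $0<r\le1$. On $S\cap Q(x,r)$, the function $f$ is within $Cr^\delta$ of an affine function of $y$. For $r\ge t/2$ take zero. For $t^2/8\le r<t/2$ take $t^{2\delta-3}y_2$. For smaller $r$ the cube meets only one of the two curves, and Taylor's formula in $y_1$ applies.

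So $f$ belongs to the space $B^{\alpha-1/p}_{pq}(S)$, defined by local approximations as in \cite{IV}, whenever $0<\alpha-1/p<\delta$. But $f$ is not Lipschitz, because $t^{2\delta-1}/t^2\to\infty$ as $t\to0$. Hence it is not a trace of $B^\alpha_{pq}(\R^2)$ if $\alpha-2/p>1$. Both conditions on $\alpha$ can be met when $p$ is large.
\end{rmk}

\end{document}
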